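\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title{Random Signed Graphs, Nodal Domains, and\\ Wigner--Dyson Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
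\maketitle

\begin{abstract}
In 2022, Ge and Liu defined nodal domains on signed graphs and bounded their number for eigenfunctions of symmetric matrices. In this paper, we find this number for a typical signature. Take any sequence of $d$-regular Ramanujan graphs, $d\geq3$, with $N$ vertices and girth tending to infinity, and sign the edges at random. With probability exponentially close to one, every eigenfunction whose eigenvalue $\lambda$ stays away from $0$ and from the spectral edges has $(c_d(\lambda)+o(1))N$ nodal domains, where $c_d(\lambda)>0$ is the nodal density of the Gaussian wave on the regular tree. We also prove that all but $o(N)$ normalized eigenfunctions converge locally to the Gaussian wave of variance one, and that the local eigenvalue statistics, averaged over the energy, are those of the Gaussian orthogonal ensemble. The proofs exploit the freedom to reverse the sign of an edge on which a function vanishes.
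\end{abstract}

\section{Introduction}

Courant's theorem says that the $k$-th eigenfunction of a membrane has at most $k$ nodal domains. Its analogue for generalized Laplacians on graphs is due to Davies, Gladwell, Leydold, and Stadler \cite{DGLS}, and Berkolaiko \cite{Be} found a lower bound in terms of the number of cycles. Mohammadian \cite{Mo} and Ge and Liu \cite{GL} treated arbitrary symmetric matrices, the latter through switching invariant nodal domains on signed graphs. These bounds are close to each other near trees. On a regular graph the number of cycles is proportional to the number of vertices, and they do not determine the nodal count.

Quantum chaos predicts the answer. Berry \cite{Berry} conjectured that eigenfunctions of chaotic systems look like Gaussian waves, and Bohigas, Giannoni, and Schmit \cite{BGS} conjectured that their eigenvalues are spaced like those of the Gaussian orthogonal ensemble (GOE). Elon \cite{E1,E2} constructed the Gaussian wave on the regular tree and used it to explain the nodal counts observed by Dekel, Lee, and Linial \cite{DLL}. Much is now known when the \emph{graph} is random. Backhausz and Szegedy \cite{BS} proved that almost eigenvectors of random regular graphs are Gaussian waves, possibly of variance zero; see \cite{DM} for other random graphs and \cite{HHY} for variance one at the spectral edge. Linearly many nodal domains were found near the bottom of the spectrum in \cite{GMMS}. Bulk universality for random regular graphs is the subject of the recent preprints \cite{OAI,HHW}.

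For signed graphs the natural question is different: the graph is given, and only the signature varies. Nodal counts of random signatures on a fixed graph were studied by Alon and Goresky \cite{AG}, and dense random models in \cite{MU,AMU}. The same model describes the new eigenfunctions of a random $2$-lift \cite{BL}. It has only one random bit per edge. The entropy counts and switchings used for random graphs are unavailable, and there is no small perturbation. On a fixed regular expander of large girth one has quantum ergodicity \cite{AL}, which concerns quadratic averages and does not control signs or spacings.

In this paper, we establish the three predictions for random signatures on a class of expanders of large girth (Definition \ref{def:exp}). The class contains all Ramanujan graphs, in particular those of \cite{LPS}, and the girth may grow arbitrarily slowly. First, \emph{every} eigenfunction $f$ with eigenvalue $\lambda$ in a compact subinterval of $(-2\sqrt{d-1},2\sqrt{d-1})\setminus\{0\}$ has
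\[
\mathfrak S(f)=(c_d(\lambda)+o(1))N\quad\text{and}\quad\mathfrak W(f)=(c_d(\lambda)+o(1))N
\]
strong and weak nodal domains (Theorem \ref{thm:nodal}). Second, all but $o(N)$ eigenfunctions are Gaussian waves of variance one (Theorem \ref{thm:var}). Third, the eigenvalues near a random energy converge to the bulk process of the GOE (Theorem \ref{thm:goe}). To our knowledge none of these was known for random signatures on a deterministic graph of fixed degree. We do not treat a fixed energy in the third result, nor the eigenvalue $0$ or the spectral edges, and we obtain no rates.

A signed analogue of \cite{BS} would give none of the three results, because it says nothing about a function whose $\ell^2$ mass escapes to few vertices. We prove instead that almost eigenfunctions in $\ell^\alpha$ are Gaussian for arbitrarily small $\alpha>0$ (Theorem \ref{thm:wave}). Expansion shows that eigenfunctions and columns of the resolvent always have this form. Comparing the resolvent before and after reversing one sign then identifies it at all scales much larger than $1/N$ in a single step (Lemma \ref{lem:local}).

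The paper is organized as follows. Section \ref{sec:pre} fixes notation and quotes the results we use. In Section \ref{sec:loc}, we introduce local laws on signed graphs and our class of expanders. Section \ref{sec:wave} proves the Gaussian wave theorem, and Section \ref{sec:nodal} the nodal domain theorem. In Section \ref{sec:goe}, we determine the variance and the eigenvalue statistics.

\section{Preliminaries}\label{sec:pre}

Throughout, $d\ge3$, $q=d-1$, and $I$ is a compact interval of positive length in $(-2\sqrt q,2\sqrt q)\setminus\{0\}$. Constants may depend on $d$ and $I$. The graph $G=(V,E)$ is $d$-regular with $N$ vertices. For a signature $\sigma:E\to\{\pm1\}$, let $A_\sigma$ have entries $\sigma_{xy}$ on edges and $0$ elsewhere. Thus $(G,\sigma)$ is the induced signed graph of $-A_\sigma$ in the sense of \cite{GL}. A \emph{random signature} is uniformly distributed.

\begin{definition}[\cite{GL}]
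Let $f:V\to\R$. Its \emph{strong nodal domains} are the components of the graph formed by its non-zeros and the edges with $f(x)\sigma_{xy}f(y)>0$. Two non-zeros belong to the same \emph{weak nodal domain} if they are joined by a walk on which any two consecutive non-zeros $x,y$ satisfy $f(x)sf(y)>0$, where $s$ is the sign of the walk between them. The numbers of these domains are $\mathfrak S(f)$ and $\mathfrak W(f)$.
\end{definition}

A strong domain adjacent to no zero is also a weak one, so
\begin{equation}\label{eq:weak}
\mathfrak S(f)-d\,|f^{-1}(0)|\le\mathfrak W(f)\le\mathfrak S(f).
\end{equation}

Let $\sigma^e$ be $\sigma$ with the sign of $e$ reversed, and $\Delta_e=A_{\sigma^e}-A_\sigma$. We identify matrices supported on the two ends of $e$ with $2\times2$ matrices. If $\im z>0$ and $R=(A_\sigma-z)^{-1}$, then
\begin{equation}\label{eq:krein}
(A_{\sigma^e}-z)^{-1}=R-R(\Delta_e^{-1}+R_{ee})^{-1}R .
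\end{equation}

Let $\T$ be the $d$-regular tree, with root $o$, a fixed neighbour $o'$, and balls $B_r$ about $o$. For $z=\lambda+i\delta$ with $\lambda\in I$ and small $\delta\ge0$, let $\zeta$ be the root of $q\zeta^2-z\zeta+1=0$ with $\im\zeta<0$. Put
\[
m=\frac{\zeta}{\zeta^2-1},\qquad g(x,y)=m\zeta^{\operatorname{dist}(x,y)}.
\]
Then $(A_\T-z)g=\Id$ and $q|\zeta|^2\le1-c\delta$. At $\delta=0$ we write $K=\im g$. Here $\rho(\lambda)=K(o,o)/\pi$ is the Kesten--McKay density, and $K(o,o')=\lambda K(o,o)/d$.

Let $\cS_r$ be the space of real functions on $B_r$ satisfying $A_\T h=\lambda h$ on $B_{r-1}$. Its elements extend to solutions on $\T$.

\begin{lemma}
For $r\geq1$, the restriction of $K$ to $B_r$ is positive semidefinite with range $\cS_r$.
\end{lemma}
\begin{proof}
Let $P$ be the projection onto the sphere of radius $r$. On $B_r$, the matrix $g$ is the inverse of $A_{B_r}-\lambda+q\zeta P$. Hence $K=-q\im\zeta\cdot gPg^*$ has the same rank as $P$, which is $\dim\cS_r$. Its columns lie in $\cS_r$.
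\end{proof}

We give $\cS_r$ the inner product in which the product of $K(\cdot,y)$ and $h$ is $h(y)$. We call $Y\subset B_r$ a \emph{coordinate set} if restriction $\cS_r\to\R^Y$ is bijective. Then $K(Y,Y)$ is invertible.

We use the following known results.

\begin{lemma}[Geometric Brascamp--Lieb inequality \cite{Ba}]\label{lem:BL}
Let $\Pi$ be an orthogonal projection in $\R^V$, $p_x=\Pi(x,x)$, and $\varphi_x\ge0$. Omitting factors with $p_x=0$,
\[
\int_{\operatorname{ran}\Pi}\prod_x\varphi_x(u(x))^{p_x}\,du\le\prod_x\Big(p_x^{-1/2}\int_\R\varphi_x\Big)^{p_x}.
\]
\end{lemma}

\begin{lemma}[\cite{Da}]\label{lem:dawid}
If the law of an infinite sequence of random vectors in $\R^J$ is invariant under orthogonal transformations of finitely many indices, then the sequence is a mixture of i.i.d.\ centred Gaussian sequences.
\end{lemma}

The circular orthogonal ensemble (COE) is the unique law on symmetric unitary $n\times n$ matrices invariant under $U\mapsto WUW^T$ for all unitary $W$. Its eigenangles, multiplied by $n/2\pi$, converge to the process $\mathrm{Sine}_1$, which is also the bulk limit of the GOE at unit density \cite{Fo}. Finally, the weak type $(1,1)$ bound for Stieltjes transforms says that $\{\lambda:|(A_\sigma-\lambda-i\delta)^{-1}(x,y)|>t\}$ has measure at most $C/t$, uniformly in $\delta>0$.

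\section{Local laws and expanders}\label{sec:loc}

\begin{definition}[Local law]
A \emph{frame} of $(G,\sigma)$ is a pair $\omega=(\iota,s)$, where $\iota:\T\to G$ is a covering map and $s:\T\to\{\pm1\}$ satisfies $s(x)s(y)=\sigma_{\iota(x)\iota(y)}$ on edges. For functions and matrices on $V$ we put
\[
f_\omega(x)=s(x)f(\iota x),\qquad R_\omega(x,y)=s(x)s(y)R(\iota x,\iota y).
\]
In a random frame, $\iota(o)$ and $s(o)$ are uniform and $\iota$ is extended uniformly at random. We write $\langle\cdot\rangle$ for the average over frames. The \emph{local law} of $f:V\to\R^J$ is the law of $f_\omega$.
\end{definition}

The local law is switching invariant, and $(A_\sigma f)_\omega=A_\T f_\omega$. We fix a metric for weak convergence. For a positive semidefinite $J\times J$ matrix $\Sigma$, the \emph{Gaussian wave} $\cN_{\lambda,\Sigma}$ is the centred Gaussian law with covariance $K\otimes\Sigma$.

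\begin{definition}\label{def:exp}
A vertex is \emph{private} for $S\subset V$ if its closed neighbourhood contains exactly one vertex of $S$. We call $G$ a \emph{$\kappa$-expander} if every $S$ with $|S|\le N/2$ has at least $\kappa|S|$ boundary edges, and every $S$ with $|S|\le\kappa N$ has at least $\kappa|S|$ private vertices.
\end{definition}

The tree extension in the next proof goes back to Kahale \cite{Ka}; see also \cite{HMMP}.

\begin{lemma}\label{lem:ram}
There is $\kappa=\kappa(d)>0$ such that $G$ is a $\kappa$-expander whenever the second largest eigenvalue of its unsigned adjacency matrix $A$ is at most $2\sqrt q+\kappa$.
\end{lemma}
\begin{proof}
The first condition follows from Cheeger's inequality. Suppose $S$ violates the second. Let $O$ consist of the vertices outside $S$ with at least two neighbours in $S$. Let $H$ be the graph on $S\cup O$ formed by the $e_1$ edges inside $S$ and the $e_2$ edges from $S$ to $O$. Then $2e_1\ge(1-\kappa)|S|$ and $2e_1+e_2\ge(d-\kappa)|S|$.

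For $0<t<1$, let $\varphi=1$ on $S$ and $\varphi=2t/(1+t^2)$ on $O$. Since $1+t^2(k-1)\le k(1+t^2)/2$ for $k\ge2$,
\[
b(t):=\sum_x\big(1+t^2(\deg_Hx-1)\big)\varphi(x)^2-t\varphi^TA_H\varphi\le(1+qt^2)|S|-2te_1-\frac{2t^2e_2}{1+t^2}.
\]
At $t=q^{-1/2}$ the right side is at most $-(2/\sqrt q-4/d)e_1+2\kappa|S|/d$, and $2\sqrt q<d$. So we can fix $t<q^{-1/2}$, depending only on $d$, with $b(t)\le-c|S|$ for all small $\kappa$.

Attach trees to $H$ to make it $d$-regular. The resulting graph $\hat H$ covers $G$. Extend $\varphi$ by multiplying by $t$ at each step into the trees. The quadratic form of $t^{-1}+qt-A_{\hat H}$ on this extension is $b(t)/t$. As $qt^2<1$, it stays negative after truncation at a depth depending only on $d$. Let $\psi(x)$ be the $\ell^2$ norm of the truncated function on the fibre over $x\in V$. By Cauchy--Schwarz, $\psi^TA\psi\ge(t^{-1}+qt)\|\psi\|^2$. But $\psi$ is supported on at most $C\kappa N$ vertices, so $\psi^TA\psi\le(2\sqrt q+\kappa+Cd\kappa)\|\psi\|^2$. This is impossible for small $\kappa$.
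\end{proof}

\begin{example}
The lemma applies to the graphs of \cite{LPS}, bipartite or not. By Friedman's theorem \cite{Fr}, it also applies to most large $d$-regular graphs of girth at least any given number. So for every $d\geq3$ there are $\kappa(d)$-expanders of arbitrarily large girth.
\end{example}

\begin{lemma}\label{lem:tails}
Given $\kappa$ and $J\ge0$, there are $\alpha\in(0,1]$ and $C$ with the following property. Let $G$ be a $\kappa$-expander of sufficiently large girth, $\sigma$ any signature, $\re z\in I$ and $|\im z|\le1$. Let $f:V\to\mathbb C$ be non-zero and satisfy $A_\sigma f=zf$ except at $J$ vertices at mutual distances at least $3$. Then for some $t>0$,
\[
|\{|f|\ge t\}|\ge\kappa N\quad\text{and}\quad\sum_x|f(x)/t|^{2\alpha}\le CN .
\]
\end{lemma}
\begin{proof}
Let $S=\{|f|>s\}$ with $0<|S|\le\kappa N$. At least $c|S|$ private vertices are not exceptional, where $c=c(\kappa,J)>0$. This is clear if $\kappa|S|\ge2J$. Otherwise $|S|$ is bounded. Consider a component of $S$ under the relation of being at distance at most $2$. It lies in a ball which is a tree. The outward neighbours of an outermost vertex of the component are private, and at most one of them is exceptional.

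At a non-exceptional private vertex, the equation and $|z|\geq c$ force a vertex of its closed neighbourhood outside $S$ to have $|f|>s/C_0$. Hence $|\{|f|>s/C_0\}|\ge(1+c')|S|$. It follows that $t=\inf\{s>0:|\{|f|>s\}|\le\kappa N\}$ is positive and that $|\{|f|>C_0^jt\}|\le(1+c')^{-j}\kappa N$.
\end{proof}

\section{Gaussian wave theorem}\label{sec:wave}

\begin{theorem}\label{thm:wave}
Let $J\ge1$, $0<\alpha\le2$ and $\eta>0$. There are $g_0,\eta_0,c>0$ such that, on every $d$-regular graph of girth at least $g_0$, a random signature has the following property with probability at least $1-e^{-cN}$. If $\lambda\in I$ and $f:V\to\R^J$ satisfy
\[
\sum_x|f(x)|^\alpha\le N,\qquad\sum_x|(A_\sigma f-\lambda f)(x)|^\alpha\le\eta_0N,
\]
then the local law of $f$ is within $\eta$ of a mixture of the waves $\cN_{\lambda,\Sigma}$. On $\kappa$-expanders, with constants depending also on $\kappa$, it is within $\eta$ of a single such wave.
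\end{theorem}

\begin{remark}
The value $\lambda=0$ has to be excluded. On a bipartite graph, an almost eigenfunction for $\lambda=0$ remains one when it is set to zero on one side.
\end{remark}

We argue by contradiction. A non-Gaussian almost eigenfunction would be visible in a weakly tilted measure on pairs $(\sigma,f)$, and we show that this measure has a rotational symmetry which rules it out.

\subsection{A tilted measure}

We may assume $\alpha\le1$. If the theorem fails, there are graphs $G_n$ of girth at least $n$ on which it fails for $\eta_0=1/n$ with probability at least $e^{-N/n}$. The local laws concerned form a relatively compact set. By pigeonholing along a subsequence, we obtain $\lambda\in I$, a law $\nu$, and events $\mathcal A=\mathcal A_n$ of probability $e^{-o(N)}$ as follows. Each $\sigma\in\mathcal A$ admits $f_\sigma$ with $\sum|f_\sigma|^\alpha\le N$ and $\sum|(A_\sigma-\lambda)f_\sigma|^\alpha=o(N)$, and the local laws of the $f_\sigma$ tend uniformly to $\nu$. Thus $\nu$ is carried by solutions of $A_\T h=\lambda h$. It is not a mixture of waves or, in the expander case, not a single wave.

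In the expander case it is not a proper mixture either. Indeed, fix $a\in\R^J$ and let $\varphi_r(x)$ be the average of $\min(1,(a\cdot f_\sigma)^2)$ over the $r$-ball about $x$. Since $K$ decays, under a mixture these averages at $o$ and at $o'$ converge in probability, as $r\to\infty$, to the same strictly increasing function of $a^T\Sigma a$. If $a^T\Sigma a$ were not constant, a level set of $\varphi_r$ would have density bounded away from $0$ and $1$ and arbitrarily small edge boundary relative to $N$. So in both cases $\nu$ is not a mixture of waves.

Round $(A_\sigma-\lambda)f_\sigma$ to $w:V\to\mathbb Z^J$. Then $\sum|w|^\alpha=o(N)$, so only $e^{o(N)}$ functions $w$ occur. After shrinking $\mathcal A$, we may assume that $w$ does not depend on $\sigma$. It has $o(N)$ non-zeros.

Put $z=\lambda+i\delta$, $R=(A_\sigma-z)^{-1}$ and $Z_0=\det(2\pi\im R)^{J/2}$. Let $\delta=\delta_n\to0$ so slowly that $\delta^2\ge1/n$,
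\[
\mathbb P(\mathcal A)\ge e^{-o(\delta N)},\qquad\|(A_\sigma-\lambda)f_\sigma-w\|^2=o(\delta^2N),
\]
and $\log Z_0$ is independent of $\sigma$ up to $o(\delta N)$. The last requirement can be met because $\tr A_\sigma^k$ does not depend on $\sigma$ for $k$ below the girth. By Lemma \ref{lem:soft}(ii) below, $\im R_\omega\to K$ uniformly on finite sets.

\begin{lemma}\label{lem:test}
Let $\nu'=\nu*\cN_{\lambda,\Id}$. There are a coordinate set $Y_0\subset B_r$, an index $j\le J$, and functions $X_y\in C_c^\infty((\R^J)^{Y_0})$, $y\in Y_0$, such that
\begin{equation}\label{eq:orth}
\sum_yX_y(h)h(y)=0\ \text{ for all }h,
\end{equation}
and $F(h)=\sum_{x,y}K(x,y)\,\partial X_y/\partial h_j(x)$ satisfies $\int F\,d\nu'>0$.
\end{lemma}
\begin{proof}
Otherwise all these integrals vanish. On $\cS_r^J$ the law $\nu'$ has a smooth density $p$. The function $F$ is the divergence of the field $\sum_yX_yK(\cdot,y)$ acting on $h_j$, and \eqref{eq:orth} says that this field is orthogonal to $h_1,\dots,h_J$. Thus each $\nabla_jp$ lies in the span of $h_1,\dots,h_J$ wherever these are independent.

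Express the $h_l$ in an orthonormal $J$-tuple. Moving one vector of the tuple on the unit sphere orthogonal to the others gives velocities orthogonal to the span, and so preserves $p$. If $\dim\cS_r\ge3J$, such moves connect any two orthonormal tuples, through a third one orthogonal to both. Hence $\nu'$ is invariant under simultaneous orthogonal transformations of $\cS_r$. Dividing characteristic functions, so is $\nu$. By Lemma \ref{lem:dawid}, $\nu$ is a mixture of waves, a contradiction.
\end{proof}

Let $\Pi$ be the spectral projection of $A_\sigma$ onto $[\lambda-\delta,\lambda+\delta]$. Since $\Pi\le2\delta\im R$, we can fix $\beta$ with $\Pi(x,x)\le(\beta-1)\delta$ for all $\sigma$ and $x$. For $\Lambda\ge0$ and $f:V\to\R^J$, define
\begin{gather*}
b_0=(A_\sigma-\lambda)f-w,\qquad U=\Lambda N\langle F(f_\omega)\rangle-\beta\sum_{x,l}\log(1+f_l(x)^2),\\
\cP(\sigma,f)=\exp\Big(-\frac{\|b_0\|^2}{2\delta}+\delta U\Big),\qquad Z(\Lambda)=2^{-|E|}\sum_\sigma\int\cP\,df .
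\end{gather*}
In the rest of this section, $\EE$ refers to the probability measure proportional to $\cP$. Constants $C$ may depend on $J,\alpha,F,\Lambda$, and $n$ is large.

\begin{lemma}\label{lem:Z}
There is $C_0$, independent of $\Lambda$, such that
\[
Z(0)\le Z_0e^{C_0\delta N},\qquad Z(\Lambda)\ge Z_0\exp\Big(\delta N\Big(\Lambda\int F\,d\nu'-C_0-o(1)\Big)\Big).
\]
Moreover, $\EE\|b_0\|^2\le C\delta N$, $\EE\|Rb_0\|^2\le CN$, and $\EE\sum_x\log(1+|f(x)|^2)\le CN$.
\end{lemma}
\begin{proof}
For $\sigma\in\mathcal A$ write $f=f_\sigma+u$, and let the components of $u$ be independent Gaussians with covariance $\im R=\delta((A_\sigma-\lambda)^2+\delta^2)^{-1}$. Jensen's inequality gives
\[
\log\int\cP\,df\ge\log Z_0-\frac{\|(A_\sigma-\lambda)f_\sigma-w\|^2}{2\delta}+\delta\,\EE_uU(\sigma,f_\sigma+u).
\]
The averaged local law of $f_\sigma+u$ tends to $\nu'$, and the logarithmic term of $U$ has mean $O(N)$. This proves the lower bound.

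Let $\Xi$ be a function of $A_\sigma$ with $0\le\Xi\le1/2$. We claim that
\begin{equation}\label{eq:upper}
\int\exp\Big(\frac{b_0^T\Xi b_0}{2\delta}+\delta\sum_{x,l}\log(1+f_l(x)^2)\Big)\cP\,df\le Z_0\exp\big((C_0+\Lambda\sup|F|)\delta N+J\tr\Xi\big).
\end{equation}
After bounding $F$ by its supremum, the integral factorizes over components, so let $J=1$. Integrate first over $\operatorname{ran}\Pi$, bounding the Gaussian factors of these directions by $1$. Lemma \ref{lem:BL}, applied to translates of $1/(1+t^2)$, gives at most
\[
\prod_x(\pi/\sqrt{p_x})^{p_x}\le\delta^{-\operatorname{rank}\Pi/2}e^{C\delta N}.
\]
Each of these directions contributes at least $\delta^{-1/2}$ to $Z_0$. In a remaining eigendirection, with eigenvalue $\lambda+t$ and $|t|>\delta$, the Gaussian integral exceeds the corresponding factor of $Z_0$ by the ratio $(1+\delta^2/t^2)^{1/2}(1-\Xi)^{-1/2}$. The product of these ratios is at most $\exp(\delta\tr\im R+\tr\Xi)$. This proves \eqref{eq:upper}, and with it the bound on $Z(0)$.

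The moment bounds follow from \eqref{eq:upper}, the lower bound on $Z(\Lambda)$ and Jensen's inequality, with $\Xi=1/2$ and $\Xi=\delta^2R^*R/2$.
\end{proof}

\begin{proposition}\label{prop:key}
For every fixed $\Lambda$, we have $\EE\langle F(f_\omega)\rangle\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
The function $\log Z$ is convex, with derivative $\delta N\,\EE\langle F\rangle$. By Lemma \ref{lem:Z}, $\EE\langle F\rangle\ge\int F\,d\nu'-2C_0/\Lambda-o(1)$. For large $\Lambda$ this contradicts Proposition \ref{prop:key}.
\end{proof}

It remains to prove the proposition.

\subsection{Damped resolvents}

For real $\tau$ with $|\tau|\le1$ put $Q(\tau)=m\begin{pmatrix}1&\zeta\tau\\ \zeta\tau&1\end{pmatrix}$. For $\tau:E\to[-1,1]$ consider the weighted Ihara--Bass matrix (compare \cite{WF})
\[
H(\tau)=m^{-1}\Id+\sum_e\big(Q(\tau_e)^{-1}-m^{-1}\Id_e\big).
\]
The equations for $\zeta$ and $m$ give $H(\sigma)=A_\sigma-z$. Let $T_e=-2\sigma_e(Q^{-1})'(\sigma_e)$.

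\begin{lemma}\label{lem:soft}
Let $\tau_e=\sigma_e(1-\theta_e)$ with $\theta_e\geq0$ and $\max\theta_e=o(1)$, and put $\tilde R=H(\tau)^{-1}$.
\begin{itemize}
\item[(i)] $\im H(\tau)\le-\delta-c\sum_e\theta_e\Id_e$. In particular $\|\tilde R\|\le1/\delta$.
\item[(ii)] Up to $o(1)$ in $\ell^2$, the column $\tilde R(\cdot,x)$ equals $m\prod_{e}\zeta\tau_e$ within distance $n/3$ of $x$, the product being over the path to $x$, and vanishes elsewhere. Hence its $\ell^2$ norm is $O(\delta^{-1/2})$ and its $\ell^4$ norm is $O(1)$.
\item[(iii)] Replacing $\tau_e$ by $-\tau_e$ changes $\tilde R$ by $-\tilde R(T_e+o(1))\tilde R$, where the middle matrix is supported on $e$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $Q=Q(\tau_e)$ and $W=Q(-\tau_e)^{-1}-Q^{-1}$. Since $Q(\tau)$ is affine in $\tau$,
\begin{equation}\label{eq:T}
W(\Id+QW)^{-1}=Q^{-1}(Q-Q(-\tau_e))Q^{-1}=-2\tau_e(Q^{-1})'(\tau_e).
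\end{equation}
For $\tau_e=\sigma_e$ we have $W=\Delta_e$. So $T_e=(\Delta_e^{-1}+Q)^{-1}$ and $\im T_e=-T_e(\im Q)T_e^*\le-c$. Now (i) follows from
\[
H(\tau)-H(\sigma)=\sum_e\big(\theta_eT_e/2+O(\theta_e^2)\big).
\]

Let $u$ be the function described in (ii). On an edge directed away from $x$, the matrix $Q^{-1}$ maps $u$ to $u/m$ at the initial vertex and to $0$ at the terminal one. So $H(\tau)u$ is the indicator of $x$, up to a truncation error of norm $O(e^{-c\delta n})=o(\delta)$. This gives (ii).

By (ii), $\tilde R_{ee}=Q+o(1)$. Then (iii) follows from the resolvent identity and \eqref{eq:T}.
\end{proof}

Fix $\gamma_0\ge2$ and put $\eps=\gamma_0^{-2}$. Let $\chi$ be a smooth radial probability density on the unit ball of $\R^{2J}$. For $0\le\gamma\le\gamma_0$ define
\[
r_e=\eps^{-2J}\chi(f|_e/\eps),\qquad\tau_e=\sigma_e(1-\gamma\delta r_e),\qquad R_\gamma=H(\tau)^{-1}.
\]
Thus $R_0=R$, and $R_\gamma$ is damped on the edges where $f$ nearly vanishes. Constants $C$ do not depend on $\gamma_0$, while constants $C_1$ may. The symbol $o(1)$ refers to $n\to\infty$ with $\gamma_0$ fixed, uniformly in $\gamma$.

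A \emph{source} is either a component of $b_0$, or $\delta$ times a local function. Here a local function is a real function of $(x,\sigma,f)$ which depends only on the data within distance $r_0$ of $x$, and is bounded by $C$ together with its first two derivatives in $f$. The radius $r_0$ is fixed and large in terms of $r$. For a source $b$ put $v^b=R_\gamma b$. By Lemma \ref{lem:Z} and $\|H(\tau)-H(\sigma)\|\le C_1\delta$,
\begin{equation}\label{eq:apriori}
\EE\|Rb\|^2\le CN,\qquad\EE\|v^b\|^2\le C_1N .
\end{equation}
The field $\Theta=(\im R)\nabla_f\log\cP$ has components
\begin{equation}\label{eq:score}
\Theta_l=\im\big(R\,\delta\nabla_lU\big)-\re\big(Rb_{0,l}\big).
\end{equation}
Both $\delta\nabla_lU$ and $b_{0,l}$ are sources, so $\EE\|\Theta\|^2\le CN$.

Fix a frame and a finite $Y\subset\T$ with $K(Y,Y)$ invertible. For $t\in(\R^J)^Y$, let $\xi_t$ be the combination of the columns $\im R(\cdot,\iota y)$, $y\in Y$, with $(\xi_t)_\omega|_Y=t$. Write $f=f^\perp+\xi_t$ with $t=f_\omega|_Y$. We call a value of $(\sigma,f^\perp)$ a \emph{fibre}, and denote by $p(t)$ the conditional density on it. Put
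\[
\xi^*(x)=\sum_{y\in Y}\max_{\operatorname{dist}(x,x')\le r_0}|\im R(x',\iota y)|,\qquad\Phi_b=1+\sqrt\delta\,\|\xi^*v^b\| .
\]
The next lemma says that $v^b$ is almost affine on fibres.

\begin{lemma}\label{lem:fibre}
With derivatives taken in $t$, we have $|\nabla^2\log p|\le C$ and $|\nabla\log p|\le C\max_Y|\Theta_\omega|$. Moreover,
\[
|\nabla\Phi_b|\le C_1\Phi_b,\qquad\max_x|\nabla^2v^b(x)|\le C_1\sqrt\delta\,\Phi_b,\qquad\EE\langle\Phi_b^2\rangle\le C_1 .
\]
\end{lemma}
\begin{proof}
Let $|t|=1$. Lemma \ref{lem:soft}(ii) gives $\|\xi^*\|\le C\delta^{-1/2}$ and $\|\xi^*\|_4\le C$. Also $\|(A_\sigma-\lambda)\xi_t\|\le C\sqrt\delta$, because $(A_\sigma-\lambda)\im R=\delta\re R$. The bounds on $\log p$ follow.

Let primes denote derivatives in the direction $t$, and write $v=v^b$, $H=H(\tau)$. Then $\|b'\|\le C\sqrt\delta$ and $|b''|\le C\delta(\xi^*)^2$. The matrices $H'$ and $H''$ are supported on the diagonal and the edges, with
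\[
|H'(x,x')|\le C_1\delta\min(\xi^*(x),\xi^*(x')),\qquad|H''(x,x')|\le C_1\delta\,\xi^*(x)\xi^*(x').
\]
From $v'=R_\gamma(b'-H'v)$ we get $\|v'\|\le C_1\delta^{-1/2}\Phi_b$, which bounds $\Phi_b'$. Next,
\[
v''=R_\gamma(b''-H''v-2H'v').
\]
The bracket is bounded pointwise by $C_1\delta\xi^*u$ for some $u$ with $\|u\|\le\delta^{-1/2}\Phi_b$. H\"older's inequality with exponents $4,4,2$ bounds $v''(x)$. The last estimate follows from $\langle\xi^*(x)^2\rangle\le C/(\delta N)$ and \eqref{eq:apriori}.
\end{proof}

\subsection{Reversing a sign at a zero}

For sources $a,b$ put $\Psi_{ab}(\gamma)=a^TR_\gamma b/(\delta N)$. We show that the damping hardly changes its mean.

\begin{lemma}\label{lem:ward}
We have $|\EE\Psi_{ab}(\gamma_0)-\EE\Psi_{ab}(0)|\le C/\gamma_0+o(1)$. At $\gamma=\gamma_0$,
\[
\EE\|v^b\|^2\le CN,\qquad\EE\sum_er_e\big|v^b|_e\big|^2\le CN/\gamma_0 .
\]
\end{lemma}
\begin{proof}
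Let $D_e=(v^a|_e)^TT_e\,v^b|_e$. Since $\partial_\gamma H=\frac\delta2\sum_er_e(T_e+o(1))$,
\begin{equation}\label{eq:dgamma}
\partial_\gamma\EE\Psi_{ab}=-\frac1{2N}\sum_e\EE[r_eD_e]+o(1).
\end{equation}
Use the fibres with $Y=\{o,o'\}$ and $\iota Y=e$. For a quantity $X$, let $\EE_eX=\EE[p(0)X|_{t=0}]$. This is the normalized integral of $X\cP$ over $\{f|_e=0\}$. Put
\[
M_e=1+\sum_{\operatorname{dist}(x,e)\le 2r_0}\big(|v^a(x)|^2+|v^b(x)|^2\big),\qquad\Phi=\Phi_a+\Phi_b .
\]

\emph{Step 1: comparison with exact zeros.} Fix a fibre, and let $k=|\nabla\log p(0)|$ and $p_*=p(0)e^{k/2}$. By the Hessian bound, $p\ge cp_*$ on a ball of radius $1/4$ inside the unit ball, placed in the direction of the gradient. For $|t|\le\eps$ we have $p(t)\le Cp_*$ and $|p(t)-p(0)|\le C\eps p_*$.

Let $\ell(t)$ be the first-order Taylor polynomial at $0$ of the values of $v^a,v^b$ occurring in $M_e$. On the unit ball, Lemma \ref{lem:fibre} shows that the Taylor error is $o(1)\Phi$ and that $\Phi$ varies by at most a factor $C_1$. An affine function on the unit ball is controlled by its $L^2$ norm on the smaller ball. Hence
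\[
p_*\Big(1+\sup_{|t|\le1}|\ell|^2\Big)\le C\int pM_e+o(1)\int p\Phi^2,\qquad p_*\Phi(0)^2\le C_1\int p\Phi^2 .
\]
As $r_e$ is a probability density in $t$ supported in $|t|\le\eps$, we obtain
\begin{gather}
\EE_eM_e\le C\,\EE M_e+o(1)\EE\Phi^2,\label{eq:palm}\\
|\EE[r_eD_e]-\EE_eD_e|\le(C\eps+o(1))\EE M_e+o(1)\EE\Phi^2.\label{eq:compare}
\end{gather}

\emph{Step 2: the reversal.} Suppose $f|_e=0$. Reversing $\sigma_e$ leaves $b_0$ unchanged. It changes $U$ by $O(1)$, and any other source by $O(\delta)$ at vertices near $e$. Let $X=a^TR_\gamma b$. By Lemma \ref{lem:soft}(ii) and (iii),
\[
X(\sigma^e,f)-X(\sigma,f)=-D_e+o(1)M_e,\qquad\cP(\sigma^e,f)=(1+o(1))\cP(\sigma,f).
\]
By antisymmetry,
\[
\sum_\sigma\int_{f|_e=0}\big(X(\sigma^e,f)-X(\sigma,f)\big)\big(\cP(\sigma^e,f)+\cP(\sigma,f)\big)=0 .
\]
Therefore $|\EE_eD_e|\le o(1)\EE_eM_e$. Together with \eqref{eq:dgamma}--\eqref{eq:compare}, this gives
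\begin{equation}\label{eq:ode}
|\partial_\gamma\EE\Psi_{ab}|\le C\eps\Big(1+\frac{\EE\|v^a\|^2+\EE\|v^b\|^2}N\Big)+o(1).
\end{equation}

\emph{Step 3: uniform bounds.} Since $b$ is real, Lemma \ref{lem:soft}(i) gives
\[
N\im\Psi_{bb}\ge\|v^b\|^2+c\gamma\sum_er_e\big|v^b|_e\big|^2,
\]
with equality at $\gamma=0$. Apply Gronwall's inequality to \eqref{eq:ode} with $a=b$. By \eqref{eq:apriori} and $\eps\gamma_0\le1$, we get $\EE\im\Psi_{bb}\le C$ on $[0,\gamma_0]$. This proves the last two assertions. Integrating \eqref{eq:ode} proves the first.
\end{proof}

Thus $R_{\gamma_0}b$ is small where $f$ vanishes. We deduce that it is locally a linear combination of the components of $f$.

\begin{lemma}\label{lem:rigid}
For a source $b$ and $v=R_{\gamma_0}b$,
\[
\lim_{\gamma_0\to\infty}\limsup_{n\to\infty}\EE\Big\langle\Big|\sum_{y\in Y_0}X_y(f_\omega)v_\omega(y)\Big|\Big\rangle=0 .
\]
\end{lemma}
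\begin{proof}
Let $B=B_{r+1}$, let $Y$ be a coordinate set for it, and let $h_t\in\cS_{r+1}^J$ have values $t$ on $Y$. For an edge $e$ of $B$ put $Z_e=\{t:h_t|_e=0\}$. On affine maps $\ell:(\R^J)^Y\to\mathbb C^B$ define a seminorm by
\[
\|\ell\|_*^2=\sum_e\sup_{t\in Z_e,\,|t|\le1}\big|\ell(t)|_e\big|^2+\sum_{x\in B_r}\sup_{|t|\le1}\big|\big((A_\T-\lambda)\ell(t)\big)(x)\big|^2 .
\]
Suppose $\|\ell\|_*=0$, and let $x\in B_r$. Since $d\ge3$, the spaces $Z_e$ with $e\ni x$ span $\{t:h_t(x)=0\}$. So $\ell(t)(x)=c_x\cdot h_t(x)$ for some $c_x\in\mathbb C^J$. For $x\in B_{r-1}$ the equation gives $\sum_{y\sim x}(c_y-c_x)\cdot h_t(y)=0$. Since $\lambda\ne0$, the values $h_t(y)$ are free. Hence $c_x$ is constant on $B_r$. By \eqref{eq:orth} and finite dimensionality, every $\ell$ therefore satisfies
\begin{equation}\label{eq:semi}
\Big|\sum_yX_y(h_t)\ell(t)(y)\Big|\le C_L\|\ell\|_*\qquad(|t|\le L).
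\end{equation}

Now use the fibres for $Y$ and a random frame. By Lemma \ref{lem:Z}, $f_\omega|_B$ is tight and satisfies the eigenvalue equation up to $o(1)$ in probability. So $f^\perp_\omega|_B\to0$ in probability; choose $\eta_n\to0$ such that its norm is at most $\eta_n$ with probability $1-o(1)$. Fix a large $L$. Call a fibre \emph{good} if this bound holds and some $|t|\le L$ has $|\nabla\log p(t)|\le L$ and $\Phi_b(t)\le\delta^{-1/4}$. By Lemmas \ref{lem:Z} and \ref{lem:fibre}, the event $\mathcal E$ that the fibre is good and $|t|\le L$ has probability at least $1-C/\log L-o(1)$.

On a good fibre put $\pi_L=\int_{|t|\le L}p$. For $|t|\le L$, Lemma \ref{lem:fibre} gives
\[
p(t)\ge c_L\pi_L,\qquad f_\omega|_B=h_t+o(1),\qquad v_\omega|_B=\ell(t)+o(1)
\]
with $\ell$ affine. In particular $\pi_L\|\ell\|^2\le C_L\int p\,\big|v_\omega|_B\big|^2+o(1)$, for any fixed norm $\|\ell\|$. To bound the term of an edge $e$ in $\|\ell\|_*$, use as coordinates a point of the unit ball of $Z_e$ and the value $f_\omega|_e$, and integrate against $r_{\iota e}$. This gives
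\begin{align*}
\pi_L\|\ell\|_*^2\le{}&C_L\int p\Big(\sum_er_{\iota e}\big|v_\omega|_e\big|^2+\sum_{x\in B_r}\big|\big((A_\T-\lambda)v_\omega\big)(x)\big|^2\Big)\\
&+(C_L\eps^2+o(1))\,\pi_L(1+\|\ell\|^2).
\end{align*}
We have $\|(A_\sigma-\lambda)v\|\le\|b\|+C_1\delta\|v\|$, whose mean square is $o(N)$. By Lemma \ref{lem:ward}, the mean of $1_{\mathcal E}\|\ell\|_*^2$ is thus at most $C_L/\gamma_0+o(1)$. By \eqref{eq:semi}, the contribution of $\mathcal E$ to the expectation in the lemma vanishes in the double limit.

The complement of $\mathcal E$ contributes at most $C(\log L)^{-1/2}+o(1)$, by Cauchy--Schwarz and $\EE\|v\|^2\le CN$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Integrate by parts in $f_j$ along the columns of $\im R$. Since $\im R_\omega\to K$,
\[
\EE\langle F\rangle=-\EE\Big\langle\sum_yX_y(f_\omega)(\Theta_j)_\omega(y)\Big\rangle+o(1).
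\]
Define the source $a$ by $a^Tv/(\delta N)=\langle\sum_yX_y(f_\omega)v_\omega(y)\rangle$ for all $v$. By \eqref{eq:score}, it suffices to show that $\EE\Psi_{ab}(0)\to0$ for every source $b$. By Lemma \ref{lem:ward}, this quantity is within $C/\gamma_0+o(1)$ of $\EE\Psi_{ab}(\gamma_0)$. Now apply Lemma \ref{lem:rigid}.
\end{proof}

\section{Nodal domain theorem}\label{sec:nodal}

Let $\mathcal C$ be the sign cluster of $o$ for the scalar wave $\cN_{\lambda,1}$. With $1/\infty=0$, define
\[
c_d(\lambda)=\EE\,\frac1{|\mathcal C|}.
\]

\begin{theorem}\label{thm:nodal}
Let $\kappa,\eta>0$. There are $g_0,c>0$ such that, on every $d$-regular $\kappa$-expander of girth at least $g_0$, a random signature has the following property with probability at least $1-e^{-cN}$. Every eigenfunction $f$ of $A_\sigma$ with eigenvalue $\lambda\in I$ has at most $\eta N$ zeros, and
\[
|\mathfrak S(f)-c_d(\lambda)N|\le\eta N,\qquad|\mathfrak W(f)-c_d(\lambda)N|\le\eta N .
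\]
Moreover, $c_d(\lambda)>0$.
\end{theorem}

\begin{remark}
If $f$ is the $k$-th eigenfunction of $-A_\sigma$, then $k/N=\int_\lambda^{2\sqrt q}\rho+o(1)$. So the theorem gives the nodal count as a function of the index. Applied to $-\sigma$, it shows that the dual count $\overline{\mathfrak S}(f)$ of \cite{GL} is $(c_d(-\lambda)+o(1))N$.
\end{remark}

\begin{proof}
By Lemma \ref{lem:tails} with $J=0$, we can scale $f$ so that $\sum|f|^\alpha\le N$ and $|f|\ge c$ on at least $\kappa N$ vertices. By Theorem \ref{thm:wave}, its local law is as close as we wish to a wave $\cN_{\lambda,\Sigma}$. The two bounds on $f$ keep $\Sigma$ in a compact subset of $(0,\infty)$. Such a wave almost surely has no zeros. Hence $f$ has few zeros, and the law of the sign pattern of $f_\omega$ on any fixed ball is close to that of $\cN_{\lambda,1}$.

Now $\mathfrak S(f)$ is the sum, over non-zeros $x$, of the reciprocal size of the strong nodal domain of $x$. If the girth exceeds $2r+1$, the sign pattern on the $r$-ball about $x$ determines this reciprocal up to $1/r$. This proves the estimate for $\mathfrak S$, and \eqref{eq:weak} gives the one for $\mathfrak W$.

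Finally, $K(\cdot,o)$ is positive at $o$ and negative on some sphere, since $\zeta$ is not real. The wave has full support in $\cS_r$, so it has the same property with positive probability. In that event $\mathcal C$ is finite.
\end{proof}

\section{Variance one and GOE statistics}\label{sec:goe}

In this section $G_n$ is a sequence of $d$-regular $\kappa$-expanders with girth tending to infinity, and $\sigma$ is a random signature. Let $\psi_1,\dots,\psi_N$ be a real orthonormal eigenbasis of $A_\sigma$, with eigenvalues $\lambda_i$. The energy $\lambda$ is uniform on $I$ and independent of $\sigma$. Probabilities include the choice of $\lambda$ and of the frames.

\begin{theorem}\label{thm:var}
With probability tending to one, for all but $o(N)$ indices $i$ the local law of $\sqrt N\psi_i$ is within $o(1)$ of the Gaussian wave with eigenvalue $\lambda_i$ and variance one.
\end{theorem}

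\begin{theorem}\label{thm:goe}
The point process $\{N\rho(\lambda)(\lambda_i-\lambda)\}_{i=1}^N$ converges in distribution to $\mathrm{Sine}_1$.
\end{theorem}

Both rest on the following local law for the resolvent.

\begin{lemma}\label{lem:local}
Let $y_n\to\infty$ with $y_n=o(N)$, and let $R=(A_\sigma-\lambda-iy_n/N)^{-1}$. Then $R_\omega(x,x')-g(x,x')\to0$ in probability for all $x,x'\in\T$, where $g$ is taken at the real energy $\lambda$.
\end{lemma}
\begin{proof}
By the weak type bound, the entries of $R_\omega$ are tight. Pass to a subsequence along which $(\lambda,R_\omega)$ converges in law to $(\lambda,\mathsf R)$. Then $\mathsf R$ is symmetric, $(A_\T-\lambda)\mathsf R=\Id$ and $\im\mathsf R\ge0$. Also,
\begin{equation}\label{eq:far}
\frac1N\sum_{x'}|R(x,x')|^2=\frac{\im R(x,x)}{y_n}\to0
\end{equation}
in probability for a random vertex $x$.

\emph{Step 1: a supply of Gaussian waves.} Choose $J$ independent random vertices. With high probability they are at mutual distances at least $3$. Let $\mathcal W$ be the complex span of the corresponding columns of $R$. Lemma \ref{lem:tails} applies to every non-zero $f\in\mathcal W$. If $\sum|f|^\alpha=N$, it gives $|f|\ge c_J$ on $\kappa N$ vertices and $\max|f|^\alpha\le C_J\sqrt N$. Hence $\sum|(A_\sigma-\lambda)f|^\alpha=o(N)$.

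Among $J$-tuples in $\mathcal W$ with $\sum_x|f_l|^\alpha\le N$, choose one whose determinant has maximal modulus. Then $\sum_x|\sum_la_lf_l|^\alpha\ge N\max|a_l|^\alpha$. Apply Theorem \ref{thm:wave} to the real and imaginary parts of this tuple. With high probability its local law is within $o(1)$ of a Gaussian wave whose Hermitian covariance is bounded above and below. After a change of basis, depending only on $\sigma$, $\lambda$ and the chosen vertices, this covariance is $K\otimes\Id$. By Chebyshev's inequality, on any fixed ball
\begin{equation}\label{eq:sample}
\frac1J\sum_l(f_l)_\omega(f_l)_\omega^*-K\longrightarrow0
\end{equation}
in probability, as $n\to\infty$ and then $J\to\infty$.

\emph{Step 2: reversing one sign.} Fix an edge $e$ of $\T$. Reverse the sign of $\iota e$, and multiply the function $s$ of the frame by $D$, where $D=\pm1$ on the two sides of $e$. On any fixed ball, this preserves the joint law of the signature and the frame. By \eqref{eq:krein}, a basis of the new space $\mathcal W$ is
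\[
f_l'=f_l-R(\cdot,\iota e)\,T\,f_l|_{\iota e},\qquad T=(\Delta_{\iota e}^{-1}+R_{\iota e,\iota e})^{-1}.
\]
The matrix $T$ is tight, since it equals $\Delta_{\iota e}-\Delta_{\iota e}R'\Delta_{\iota e}$, where $R'$ is the block of the new resolvent on $\iota e$. By \eqref{eq:far}, $f_l'-f_l\to0$ on all but $o(N)$ vertices, in probability. So the $f'_l$ also have Hermitian covariance $K\otimes\Id$ in the limit. They therefore differ from the basis chosen for the new signature by an asymptotically unitary matrix, which does not affect \eqref{eq:sample}.

Apply \eqref{eq:sample} to both signatures. Let $\Delta$ be the matrix on $e$ with off-diagonal entries $-2$ and zero diagonal. We find that, almost surely,
\begin{equation}\label{eq:iso}
LKL^*=DKD,\qquad\text{where }\ Lh=h-\mathsf R(\cdot,e)(\Delta^{-1}+\mathsf R_{ee})^{-1}h|_e .
\end{equation}

\emph{Step 3: solving \eqref{eq:iso}.} On $e$, the map $L$ acts by the invertible matrix $(\Id+\mathsf R_{ee}\Delta)^{-1}$. Taking the columns of \eqref{eq:iso} at $e$, we see that those of $\mathsf R$ are combinations of those of $K$ and $DK$. So for $u\in e$, the value $\mathsf R(x,u)$ depends only on the side of $e$ containing $x$ and on the distance from $x$ to $e$. This holds for all $d\ge3$ edges at $u$, so $\mathsf R(\cdot,u)$ is radial. Thus $\mathsf R(\cdot,u)=g(\cdot,u)+c_uK(\cdot,u)$. Symmetry and $K(o,o')\ne0$ show that $c_u=c$ is constant.

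Put $p=(\zeta+1)/(\zeta-1)$. On the even and odd functions on $e$, the matrix $\Delta$ has eigenvalues $-2$ and $2$, and $\Id+g_{ee}\Delta$ has eigenvalues $-p$ and $-1/p$. Those of $K_{ee}$ are $\im p/2$ and $\im p/(2|p|^2)$, and conjugation by $D$ exchanges them. So the block of \eqref{eq:iso} on $e$ reads
\[
|p+c\im p|=|p|=|-\bar p+c\im p| .
\]
Since $|\zeta|\ne1$, we have $\re p\ne0$. These two circles in the $c$-plane are therefore distinct, and they meet at $c=0$ and $c=-2i$. The condition $\im\mathsf R\ge0$ leaves $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Let $t_L(\psi)$ be the sum of $\psi(x)^2$ over the vertices with $N\psi(x)^2>L$. We claim that
\begin{equation}\label{eq:ui}
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1N\EE\sum_{\lambda_i\in I}t_L(\psi_i)=0 .
\end{equation}
Let $\lambda$ be uniform on a slightly larger admissible interval, and $x$ a random vertex. Put $Y=\im(A_\sigma-\lambda-iy/N)^{-1}(x,x)$, and fix $t>\pi\max\rho$. For fixed $y$, convergence to the Kesten--McKay law gives $\EE Y\to\EE\,\pi\rho(\lambda)$. By Lemma \ref{lem:local}, $\EE\min(Y,t)$ has the same limit as $n\to\infty$ and then $y\to\infty$. So $\EE(Y-t)_+$ tends to $0$ in this double limit.

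If $N\psi_i(x)^2>4yt$, then the contribution of $\psi_i$ to $Y$ is at least $2t$ on $|\lambda-\lambda_i|\le y/N$, and its integral there is $\pi\psi_i(x)^2/2$. Summing over $i$ bounds the average in \eqref{eq:ui}, for $L=4yt$, by $C\,\EE(Y-t)_+$. This proves the claim.

By Theorem \ref{thm:wave}, each $\sqrt N\psi_i$ with $\lambda_i\in I$ is close to a Gaussian wave. By \eqref{eq:ui}, its variance is close to one for most $i$. Finally, two intervals of the form $I$ contain an arbitrarily large proportion of the eigenvalues.
\end{proof}

The last proof recovers the eigenvalues from a matrix with the Cauchy law. This idea goes back to Borodin and Olshanski \cite{BO}; see \cite{AW} for the role of the scalar Cauchy law.

\begin{proof}[Proof of Theorem \ref{thm:goe}]
Put $\mu_i=N\rho(\lambda)(\lambda_i-\lambda)$. Averaging over $\lambda$ gives
\begin{equation}\label{eq:intensity}
\EE\sum_i\varphi(\mu_i)\le C\int\varphi
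\end{equation}
for every $\varphi\geq0$ that is decreasing in $|\mu|$. So the processes are tight. Let $(\lambda,\mu)$ be a subsequential limit in law.

\emph{Step 1: the limiting resolvent.} Take $k\ge2$ independent frames. Let $\hat\psi_i\in\R^{2k}$ list the values of $(\psi_i)_\omega$ at $o,o'$ in these frames, and put
\[
\mathbf R(w)=\sum_i\frac{\hat\psi_i\hat\psi_i^T}{\lambda_i-\lambda-w/(N\rho(\lambda))},\qquad\im w>0 .
\]
Let $\mathbf g$ be the direct sum of $k$ copies of $g|_{\{o,o'\}}$, and $\mathbf K=\im\mathbf g$. Define
\[
X(w)=\mathbf K^{-1/2}(\mathbf R(w)-\re\mathbf g)\mathbf K^{-1/2},\qquad\xi_i=\sqrt{\pi N\rho(\lambda)}\,\mathbf K^{-1/2}\hat\psi_i .
\]
Then
\begin{equation}\label{eq:diff}
X(w)-X(w')=\frac1\pi\sum_i\xi_i\xi_i^T\Big(\frac1{\mu_i-w}-\frac1{\mu_i-w'}\Big).
\end{equation}

The number of $\mu_i$ in a bounded interval is tight. Theorem \ref{thm:wave} applies jointly to the corresponding functions $\sqrt N\psi_i$. By \eqref{eq:ui} on a slightly larger interval, their orthonormality passes to the limit. Hence the $\xi_i$ converge to independent standard Gaussian vectors, independent of $(\lambda,\mu)$. The tails of \eqref{eq:diff} are uniformly small in mean, by \eqref{eq:intensity} and $\langle|\xi_i|^2\rangle\le C$.

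Along a further subsequence we thus obtain a limit $X$ satisfying \eqref{eq:diff}. By Lemma \ref{lem:local} and \eqref{eq:far}, $X(iy)\to i\,\Id$ in probability as $y\to\infty$. Almost surely no $\mu_i$ is zero, so \eqref{eq:diff} defines a real symmetric matrix $X(0)$. Taking $w=0$ and $w'=iy$ with $y\to\infty$ gives
\begin{equation}\label{eq:X0}
X(0)=c\,\Id+\frac1\pi\sum_i\frac{\xi_i\xi_i^T-\Id}{\mu_i}.
\end{equation}
Here $c$ is a scalar depending only on $\mu$, and the series converges in $L^2$ conditionally on $\mu$.

\emph{Step 2: the Cayley transform is a COE matrix.} Condition on $\lambda$, and put $U(w)=(X(w)-i)(X(w)+i)^{-1}$. Let $\mathcal H$ be the closed group of unitary $W$ for which $U\mapsto WUW^T$ preserves the law of $U(0)$. By \eqref{eq:X0}, it contains $O(2k)$.

Reverse the sign of the edge selected by the first frame, and adjust that frame as in Lemma \ref{lem:local}. This preserves the limiting law. By \eqref{eq:krein}, it acts by
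\[
\mathbf R\mapsto D\mathbf R(\Id+\Delta\mathbf R)^{-1}D,
\]
where $\Delta$ and $D$ involve only the first two coordinates. This is a real symplectic fractional linear map. It fixes $\mathbf g$, because reversing a sign on a tree is a switching. So it fixes $X=i\,\Id$, and acts on $U$ by a unitary matrix $W=W_1\oplus\Id_{2k-2}$, which lies in $\mathcal H$. The map is not affine, so $W$ is not real.

If $W$ normalized $\mathfrak{so}(2k)$, then $W^{-1}\overline W$ would commute with $\mathfrak{so}(2k)$. It would be a scalar, hence the identity, and $W$ would be real. Therefore the Lie algebra of $\mathcal H$ contains an element of $\mathfrak{su}(2k)\setminus\mathfrak{so}(2k)$. Since $\mathfrak{su}(2k)/\mathfrak{so}(2k)$ is irreducible under $SO(2k)$, we get $SU(2k)\subset\mathcal H$. This group is transitive on the symmetric unitary matrices of a given determinant.

It remains to find the law of $\det U(0)$. As $\lambda$ is uniform, the limit $X$ is stationary under real shifts of $w$. For an integer $l\ge1$, the bounded holomorphic function $\EE(\det U(w))^l$ is therefore constant, and it tends to $0$ as $w\to i\infty$. Letting $w\to0$ shows that $\det U(0)$ is uniform on the circle. Hence $U(0)$ is a COE matrix.

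\emph{Step 3: recovering the points.} Condition on $\mu$ and let $k\to\infty$. For fixed $L$, the vectors $\xi_i/\sqrt{2k}$ with $|\mu_i|\le L$ become orthonormal. By \eqref{eq:X0},
\[
\frac{X(0)}{2k}-\sum_{|\mu_i|\le L}\frac{\xi_i\xi_i^T}{2k\pi\mu_i}
\]
is the sum of a scalar $O(1/k)$ and a matrix whose squared Hilbert--Schmidt norm has mean at most $C\sum_{|\mu_i|>L}\mu_i^{-2}$. So, away from $0$, the eigenvalues of $X(0)/2k$ converge in probability to the points $1/(\pi\mu_i)$. The eigenvalues of $X(0)$ are $-\cot(\theta/2)$, where $\theta$ runs over the eigenangles of $U(0)$. Thus the points $-2k\theta/2\pi$ converge to $\mu$. By Step 2 they converge in law to $\mathrm{Sine}_1$, which is symmetric under reflection. Every subsequential limit $\mu$ is therefore $\mathrm{Sine}_1$.
\end{proof}

\end{document}
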